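\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Sharp $k$-plane transform estimates using entropy]{Sharp $k$-Plane Transform Estimates Using Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all mixed-norm Lebesgue estimates for the $k$-plane transform in $\R^n$, for every $1\le k\le n-1$. This proves a conjecture of Christ from 1984, including its affine-invariant boundary line. The one deep input is the Kakeya maximal estimate for lines in $\R^{n-k+1}$, which follows from OpenAI's recent work on local smoothing. We rewrite the problem as an entropy inequality, remove the $\delta^{-\eps}$ loss by conditioning on a random walk, and pass from lines to planes by the chain rule. We also prove the Kakeya maximal conjecture for $k$-planes, both in $\R^n$ and over finite fields. The finite field result, conjectured by Ellenberg, Oberlin and Tao, does not depend on OpenAI's work.
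\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $1\le k\le n-1$, put $d=n-k$, and let $G(n,k)$ be the space of $k$-dimensional subspaces of $\R^n$ with its invariant probability measure. The $k$-plane transform is
\[
 T_kf(\pi,x)=\int_\pi f(x+t)\,dt,\qquad \pi\in G(n,k),\quad x\in\pi^\perp .
\]
Write $\|F\|_{q,r}$ for the $L^q(G(n,k))$ norm of $\pi\mapsto\|F(\pi,\cdot)\|_{L^r(\pi^\perp)}$. We want to know for which exponents
\begin{equation}\label{eq:main}
 \|T_kf\|_{q,r}\le C\|f\|_{L^p(\R^n)}.
\end{equation}
Dilations, slowly decaying radial functions and thin tubes show that one must have
\begin{equation}\label{eq:range}
 \frac np-\frac dr=k,\qquad 1\le p<\frac nk,\qquad 1\le q\le d\,p'.
\end{equation}
Christ \cite{Ch} conjectured that these conditions suffice. The case $k=1$, studied earlier by Drury \cite{Dr}, is a strong form of the Kakeya maximal conjecture in which no $\delta^{-\eps}$ loss is permitted.

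\begin{theorem}\label{thm:main}
For all $1\le k\le n-1$, the estimate \eqref{eq:main} holds whenever \eqref{eq:range} does.
\end{theorem}

Christ proved this for $k\ge n/2$, and for $k<n/2$ in the range $p\le\frac{n+1}{k+1}$. Table~\ref{tab:range} compares the two ranges.

\begin{table}[ht]
\caption{The range of $p$ in which \eqref{eq:main} holds with $q=dp'$.}\label{tab:range}
\small
\begin{tabular}{c|ccccccc}
$(n,k)$ & $(3,1)$ & $(4,1)$ & $(5,2)$ & $(6,2)$ & $(7,3)$ & $(9,2)$ & $(12,3)$\\\hline
\cite{Ch}: $p\le$ & $2$ & $5/2$ & $2$ & $7/3$ & $2$ & $10/3$ & $13/4$\rule{0pt}{2.6ex}\\
Theorem~\ref{thm:main}: $p<$ & $3$ & $4$ & $5/2$ & $3$ & $7/3$ & $9/2$ & $4$
\end{tabular}
\end{table}

The limiting case $r=\infty$ concerns maximal functions. For $0<\delta\le1$ let $P_\delta(\pi)=\{x+t:x\in\pi^\perp,\ |x|\le\delta,\ t\in\pi,\ |t|\le1\}$, and set
\[
 M_\delta f(\pi)=\sup_{z\in\R^n}\delta^{-d}\int_{z+P_\delta(\pi)}|f| .
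\]
Part (i) of the next theorem is the Kakeya maximal conjecture for $k$-planes. For $k=1$ it is our input; it is new for $2\le k<n/2$.

\begin{theorem}\label{thm:maximal}
Let $1\le k\le n-1$.
\begin{itemize}
\item[(i)] For every $\eps>0$, $\|M_\delta f\|_{L^n(G(n,k))}\le C_\eps\delta^{-\eps}\|f\|_{L^{n/k}(\R^n)}$.
\item[(ii)] If $k\ge2$ and $p>n/k$, then $\|T_kf\|_{n,\infty}\le C_p\|f\|_p$ for all continuous $f$ supported in the unit ball.
\end{itemize}
\end{theorem}

Over finite fields we obtain the endpoint itself, as conjectured in \cite[Section~4]{EOT}.

\begin{theorem}\label{thm:finite}
Let $\F$ be a finite field and $1\le k\le n-1$. For every $f\colon\F^n\to\mathbb C$,
\[
 \Bigl(\sum_\pi\Bigl(\max_{z\in\F^n}\sum_{y\in z+\pi}|f(y)|\Bigr)^n\Bigr)^{1/n}
 \le C_n|\F|^{k(n-k)/n}\|f\|_{\ell^{n/k}(\F^n)},
\]
where $\pi$ runs over the $k$-dimensional subspaces of $\F^n$.
\end{theorem}

\subsection{Relation to other results}
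Oberlin and Stein \cite{OS} settled \eqref{eq:main} for hyperplanes, and Duoandikoetxea, Naibo and Oruetxebarria \cite{DNO} did so for radial functions. Beyond Christ's range, Wolff \cite{Wo98}, {\L}aba and Tao \cite{LT} and R.~Oberlin \cite{Ob10} proved X-ray estimates that lose an $\eps$ in regularity or in the exponents. Bourgain \cite{Bo} and R.~Oberlin \cite{Ob07,Ob10} obtained partial results for the $k$-plane maximal function by induction on $k$. The recent paper \cite{LPSW} treats a different question, the volume of unions of thickened codimension-two planes under non-concentration conditions.

Incidence estimates for tubes were also the source of recent progress on restriction, for instance in \cite{Wang1}, which was our starting point. That line of work was overtaken by OpenAI's proof of the local smoothing conjecture \cite{OAI}; see \cite{Wang2} for an exposition. One consequence of \cite{OAI} is the Kakeya maximal estimate for lines in every dimension (Theorem~\ref{thm:kakeya}). What we prove here is that this estimate in $\R^{n-k+1}$ implies Theorems~\ref{thm:main} and~\ref{thm:maximal}. These two theorems therefore rest on the preprint \cite{OAI}, and only through Theorem~\ref{thm:kakeya}. Theorem~\ref{thm:finite} rests on \cite{EOT} alone.

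To our knowledge neither step of the implication was known. Standard interpolation from Theorem~\ref{thm:kakeya} gives only local X-ray estimates with non-sharp exponents. Applying these $k$ times along a flag approaches $p=n/k$, but with $q=n-k+1$ instead of $q=n$. Theorem~\ref{thm:maximal}(ii) shows that a closed set containing a translate of every $k$-plane has positive measure when $k\ge2$; that particular consequence of Theorem~\ref{thm:kakeya} already follows from Bourgain's argument \cite{Bo}.

One natural question is left open. For $2\le k<n/2$ we do not prove the Lorentz endpoint $L^{n/k,1}\to L^n(L^\infty)$, which would extend the hyperplane result of \cite{OS}.

\subsection{Notation and conventions}
We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on the dimensions and on fixed exponents. Dependence on a small parameter is shown by a subscript. The Lebesgue measure of $S$ is $|S|$. A \emph{body} is a compact convex set $K=-K$ with nonempty interior, and $\|\cdot\|_K$ is the norm with unit ball $K$. The letter $\varrho$ denotes a probability density or conditional density, identified by its arguments. We write $h$ for differential entropy, $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information.

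\subsection{Strategy of the proof}
Choose at random a $k$-plane $\Pi$ with direction $\pi$, and a point $Z$ on it with coordinate $t\in\pi$. By the duality between Lebesgue estimates and entropy inequalities, as in Carlen and Cordero-Erausquin \cite{CC}, Christ's conjecture says that for every $\eps>0$
\begin{equation}\label{eq:entropy}
 h(\pi)+n\,h(t\mid\Pi)-k\,h(Z)\le\eps\,I(\pi;Z)+C_\eps .
\end{equation}
To see what this means for $k=1$, take $m$ disjoint $\delta$-tubes in each direction, shaded with density $\lambda$, with $\mu$ tubes through each shaded point. Then \eqref{eq:entropy} reads
\[
 \frac\mu m\lesssim_\eps\lambda^{-(n-1)}\Bigl(\frac{\delta^{1-n}}\mu\Bigr)^\eps .
\]
This is the Kakeya case $(a,b)=(0,n-1)$ of the incidence estimates considered in \cite{Wang1}, except that the loss depends only on the proportion of directions that a point sees. There are two steps.
\begin{itemize}
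\item[(i)] \emph{Removing the loss for lines.} Theorem~\ref{thm:kakeya} gives \eqref{eq:entropy} when $Z$ fills a good part of a convex body. In general there is no such body, and since \eqref{eq:entropy} is affine invariant there is no preferred scale or shape. We show that if the left side of \eqref{eq:entropy} is positive, then the chords through each point nearly fill a body, and that neighboring points have similar bodies. Then we walk at random along the lines and condition on the position after $2j$ steps. This confines $Z$ to one body. The costs for different $j$ telescope, so one of them is small.
\item[(ii)] \emph{From lines to planes.} Let $k=2$, and consider planes $y=x+t_1A_1+t_2A_2$. Suppose that the slopes $A_1$ fill a set of measure $a_1$, and for each of them the slopes $A_2$ fill a set of measure $a_2$. Suppose that on each plane a set $E$ contains length $\lambda_1$ of the line $t_2=c$, for a set of $c$ of measure $\lambda_2$. The Kakeya estimate in the slices $t_2=c$ gives $|E|\gtrsim\lambda_2\lambda_1^{d+1}a_1$, up to losses. The same estimate for the projection of $E$ along the first direction gives $|E|\gtrsim\lambda_1\lambda_2^{d+1}a_2$. Neither is the bound we want, but their product $|E|^2\gtrsim(\lambda_1\lambda_2)^na_1a_2$ is. For general $k$ we multiply $k$ such estimates.
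\end{itemize}

Several ingredients have precedents. Counting pairs of points on a line is Drury's method \cite{Dr}. That near-extremal sets for Radon-like transforms resemble convex bodies was shown by Christ \cite{ChQ}. Conditionally independent copies and telescoping mutual information are used as in Tao \cite{TaoSum,TaoReg}. Entropy and projections along a flag were applied to $k$-planes over finite fields by Dhar, Dvir and Lund \cite{DDL}. The combination of Kakeya estimates with $L^2$ smoothing is Bourgain's \cite{Bo}.

Section~\ref{sec:prelim} sets up the entropy formulation and the tools. Step (i) is carried out in Section~\ref{sec:lines}. Section~\ref{sec:proof} contains step (ii) and the proofs of the three theorems.

\section{Preliminaries}\label{sec:prelim}
\subsection{Entropy and random flags}
We use freely the chain rules for $h$ and $I$, the data processing inequality, the identity $h(\xi\mid W)=h(\xi)-I(\xi;W)$, and the bound $h(\xi)\le\log|S|$ for $\xi$ with values in $S$; see \cite{CT}. If $\xi$ has density $\varrho$ and $\varphi\ge0$, then $\E[\varphi(\xi)/\varrho(\xi)]\le\int\varphi$, and therefore
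\begin{equation}\label{eq:gibbs}
 \E\log\frac{\varphi(\xi)}{\varrho(\xi)}\le\log\int\varphi,\qquad
 \E\log^+\frac{\varphi(\xi)}{\varrho(\xi)}\le\int\varphi .
\end{equation}
Conditioning on a variable $N$ with values in $\{0,1,2,\dots\}$ lowers an entropy by at most $H(N)$. By \eqref{eq:gibbs} with $\varphi(l)=e^{-\eps l}$,
\begin{equation}\label{eq:label}
 H(N)\le\eps\,\E N+C_\eps .
\end{equation}

\begin{definition}[Two parametrizations]\label{def:param}
A point $Z$ on a $k$-plane is described by a triple $(a,x,t)$, with $x\in\R^d$ and $t\in\R^k$, in one of two ways.
\begin{itemize}
\item[(G)] $a=\pi\in G(n,k)$ and $Z=x+t$, where $\pi^\perp$ and $\pi$ are identified with $\R^d$ and $\R^k$ by measurably chosen orthonormal bases.
\item[(M)] $a=A$ is a $d\times k$ matrix with entries in $[-1,1]$, with Lebesgue measure, and $Z=(t,x+At)$.
\end{itemize}
In both cases put $T_kf(a,x)=\int f(Z)\,dt$.
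\end{definition}

For fixed $a$ the map $(x,t)\mapsto Z$ preserves volume. After a permutation of the coordinates, every $k$-dimensional subspace is the graph of a matrix as in (M): take a largest $k\times k$ minor of a basis. On each of these charts the measures in (G) and (M) are comparable. Hence \eqref{eq:main} holds in one parametrization if and only if it holds in the other.

\begin{definition}[Random flags]
A \emph{random flag} is a random triple $(a,x,t)$ that has a density, with $(x,t)$ bounded and $h(a,x,t)>-\infty$. Its plane is $\Pi=(a,x)$. Its \emph{defect} and \emph{information} are
\[
 D=h(a)+n\,h(t\mid\Pi)-k\,h(Z),\qquad I=I(a;Z).
\]
\end{definition}

A random flag takes values in a set of finite measure, so its marginal and conditional entropies are bounded above. By the chain rule they are then all finite, and the logarithms of the corresponding densities are integrable. Moreover
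\begin{equation}\label{eq:identity}
 h(x\mid a)+h(t\mid\Pi)=h(Z\mid a)=h(Z)-I,
\end{equation}
so $h(Z)$ and $I$ are finite too.

\subsection{Duality}
\begin{lemma}\label{lem:duality}
Let $1\le p,q,r<\infty$ and $C>0$, and let $\Omega$ be a ball or $\R^n$. In either parametrization, the following are equivalent.
\begin{itemize}
\item[(a)] $\|T_kf\|_{q,r}\le C\|f\|_p$ for all $f\ge0$ supported in $\Omega$.
\item[(b)] Every random flag with $Z\in\Omega$ satisfies
\[
 h(t\mid\Pi)+\tfrac1r\,h(x\mid a)+\tfrac1q\,h(a)\le\tfrac1p\,h(Z)+\log C .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Given $f$, put $F=T_kf$ and $\Phi(a)=\|F(a,\cdot)\|_r$. By \eqref{eq:gibbs}, each of
\[
 \log\frac{f(Z)}{F(a,x)\,\varrho(t\mid a,x)},\qquad
 \frac1r\log\frac{F(a,x)^r}{\Phi(a)^r\varrho(x\mid a)},\qquad
 \frac1q\log\frac{\Phi(a)^q}{\|F\|_{q,r}^q\,\varrho(a)}
\]
has expectation at most $0$. Adding them gives
\begin{equation}\label{eq:three}
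 h(t\mid\Pi)+\tfrac1r\,h(x\mid a)+\tfrac1q\,h(a)+\E\log f(Z)\le\log\|F\|_{q,r}.
\end{equation}
If (a) holds, take for $f^p$ the density of $Z$. This gives (b).

Conversely, let $f\ge0$ be bounded, with bounded support in $\Omega$ and $\int f>0$. Define the law of $(a,x,t)$ so that the three logarithms vanish. The function $F(a,\cdot)$ has integral $\int f$ and uniformly bounded support, so $\Phi$ is bounded above and below. The joint density is therefore bounded, and we have a random flag for which \eqref{eq:three} is an equality. By \eqref{eq:gibbs}, $\frac1ph(Z)+\E\log f(Z)\le\log\|f\|_p$. Thus (b) gives (a) for this $f$, and monotone convergence gives it in general.
\end{proof}

\begin{lemma}\label{lem:form}
In either parametrization, \eqref{eq:main} holds for all exponents in \eqref{eq:range} if and only if, for every $\eps>0$, all random flags satisfy $D\le\eps I+C_\eps$.
\end{lemma}
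\begin{proof}
The case $p=1$ is Fubini's theorem, and by H\"older's inequality we may take $q=dp'$. The remaining exponents are
\[
 \frac1p=1-\theta+\frac{\theta k}n,\qquad\frac1q=\frac\theta n,\qquad\frac1r=1-\theta\qquad(0<\theta<1).
\]
If we eliminate $h(x\mid a)$ by \eqref{eq:identity}, then Lemma~\ref{lem:duality}(b) becomes $\frac\theta nD\le(1-\theta)I+\log C$. The ratio $n(1-\theta)/\theta$ takes every positive value.
\end{proof}

\subsection{Two Kakeya estimates}
The first is a consequence of \cite[Theorem~1.1]{OAI}. Local smoothing implies the Bochner--Riesz and restriction conjectures \cite{Tao99}, and restriction implies the Kakeya maximal conjecture \cite{Bo,Wo99}.

\begin{theorem}[Kakeya maximal estimate; OpenAI]\label{thm:kakeya}
For $n\ge2$, $k=1$ and $\eps>0$,
\[
 \|M_\delta f\|_{L^n(G(n,1))}\le C_{n,\eps}\,\delta^{-\eps}\|f\|_{L^n(\R^n)} .
\]
\end{theorem}

\begin{theorem}[Finite fields; Ellenberg--Oberlin--Tao \cite{EOT}]\label{thm:EOT}
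Theorem~\ref{thm:finite} holds for $k=1$ and all $n\ge2$.
\end{theorem}

Fix a smooth $\psi\ge0$ supported in the unit ball, with $\int\psi=1$. Put $\psi_j=2^{jn}\psi(2^j\cdot)$ for $j\ge0$ and $\psi_{-1}=0$. For $f$ supported in the unit ball let $g_j=f*(\psi_j-\psi_{j-1})$, so that $f=\sum_{j\ge0}g_j$. Then
\begin{equation}\label{eq:smoothing}
 \|T_1g_j\|_{n,n}\lesssim2^{-j/n}\|f\|_n .
\end{equation}
This is trivial for $j=0$. For $j\ge1$, Plancherel's theorem gives $\|T_1g\|_{2,2}^2=c\int|\hat g(\xi)|^2|\xi|^{-1}d\xi$, and $|\hat\psi_j-\hat\psi_{j-1}|\lesssim\min(1,2^{-j}|\xi|)$. Hence $\|T_1g_j\|_{2,2}\lesssim2^{-j/2}\|f\|_2$. Interpolation with $\|T_1g_j\|_{\infty,\infty}\lesssim\|f\|_\infty$ gives \eqref{eq:smoothing}.

When $k=1$ we use (G), write $\omega$ for the direction and for its chosen unit vector, and write $L=(\omega,x)$ for the line.

\begin{lemma}[Local estimate]\label{lem:local}
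Let $k=1$ and $0<\eta\le1$. For every random flag, every $w\in\R^n$ and every body $K$,
\[
 D\le\eta\bigl(\log|K|-h(Z\mid\omega)\bigr)+(2n+2)\,\eta\,\E\log^+\|Z-w\|_K+C_\eta .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the unit ball.} Let $f$ be supported in the unit ball. Since $|T_1g_j(\omega,x)|\lesssim M_{2^{-j}}f(\omega)$, Theorem~\ref{thm:kakeya} gives $\|T_1g_j\|_{n,\infty}\lesssim_\eps2^{j\eps}\|f\|_n$. Put $r=n/\eta$. By \eqref{eq:smoothing} and H\"older's inequality,
\[
 \|T_1g_j\|_{n,r}\le\|T_1g_j\|_{n,n}^{\eta}\|T_1g_j\|_{n,\infty}^{1-\eta}\lesssim_\eps2^{j(\eps-1/r)}\|f\|_n .
\]
Taking $\eps<1/r$ and summing, we get $\|T_1f\|_{n,r}\lesssim_\eta\|f\|_n$. By Lemma~\ref{lem:duality}, a random flag with $|Z|\le1$ satisfies $D\le-\eta\,h(x\mid\omega)+C_\eta$. Since $h(t\mid L)\le\log2$, it follows from \eqref{eq:identity} that $D\le-\eta\,h(Z\mid\omega)+C_\eta$.

\emph{Step 2: affine invariance.} Apply to the line and the point an invertible affine map with linear part $S$. The induced map on directions has Jacobian $|\det S|\,|S\omega|^{-n}$, and lengths along the line are multiplied by $|S\omega|$. So $h(\omega)$ increases by $\log|\det S|-n\,\E\log|S\omega|$, and $h(t\mid L)$ increases by $\E\log|S\omega|$. Both $h(Z)$ and $h(Z\mid\omega)$ increase by $\log|\det S|$. Thus $D$ does not change. By John's theorem and Step~1, if $Z\in w+K$ then
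\begin{equation}\label{eq:inbody}
 D\le\eta\bigl(\log|K|-h(Z\mid\omega)\bigr)+C_\eta .
\end{equation}

\emph{Step 3: tails.} Let $N=\lceil\log^+\|Z-w\|_K\rceil$, and apply \eqref{eq:inbody}, with the body $e^NK$, to the flag conditioned on $N$. The average of the conditional defects is at least $D-(n+1)H(N)$. Also $h(Z\mid\omega,N)\ge h(Z\mid\omega)-H(N)$. Hence
\[
 D\le\eta\bigl(\log|K|-h(Z\mid\omega)\bigr)+n\eta\,\E N+(n+2)H(N)+C_\eta .
\]
Now use \eqref{eq:label} with $\eps=\eta$.
\end{proof}

\subsection{Two facts about convex bodies}
\begin{lemma}\label{lem:nested}
If $K\subset K'$ are bodies in $\R^n$, then $K'\subset n\frac{|K'|}{|K|}K$.
\end{lemma}
\begin{proof}
Let $u\in K'\setminus\{0\}$ and $s=\|u\|_K$. Choose a unit vector $e$ and $b>0$ such that $|y\cdot e|\le b$ on $K$ and $u\cdot e=sb$. Let $\Sigma=K\cap e^\perp$. The central section is the largest of the parallel sections, so $|K|\le2b\,|\Sigma|_{n-1}$. The double cone over $\Sigma$ with apexes $\pm u$ lies in $K'$ and has volume $2sb\,|\Sigma|_{n-1}/n$. Therefore $s\le n|K'|/|K|$.
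\end{proof}

The next lemma finds a body that nearly contains a random vector with small density and small determinants.

\begin{lemma}\label{lem:body}
Let $U,U_1,\dots,U_n$ be independent random vectors in $\R^n$ with the same density $\varrho$. Suppose that $v>0$ and $m\ge0$ satisfy
\[
 \E\log^+\bigl(v\varrho(U)\bigr)\le m,\qquad
 \E\log^+\frac{|\det(U_1,\dots,U_n)|}v\le m .
\]
Then there is a parallelepiped $K=-K$ with $|K|=v$ and $\E\log^+\|U\|_K\lesssim1+m$.
\end{lemma}
\begin{proof}
After a dilation, $v=1$. For a basis $B=(u_1,\dots,u_n)$ let $K_B=\{\sum c_ju_j:|c_j|\le1\}$, and let $B^j(u)$ be $B$ with $u_j$ replaced by $u$. Then $|K_B|=2^n|\det B|$, and by Cramer's rule
\[
 \|u\|_{K_B}=\max_j|\det B^j(u)|/|\det B| .
\]
Take $B=(U_1,\dots,U_n)$. The $n+1$ subsets of size $n$ of $\{U,U_1,\dots,U_n\}$ are equally likely to have the largest determinant in absolute value. So $\Pp(U\in K_B)\ge\frac1{n+1}$.

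On the other hand, $\Pp(U\in S)\le m/M+e^M|S|$ for every Borel set $S$ and every $M>0$. Put $M=4(n+1)(1+m)$ and $\gamma=2^{-n}e^{-M}/(4n+4)$. If $|\det B|<\gamma$, then $\Pp(U\in K_B\mid B)\le\frac1{2(n+1)}$. It follows that $\Pp(|\det B|\ge\gamma)\ge\frac1{2(n+1)}$.

The nonnegative function
\[
 \Psi(B)=\log^+|\det B|+\sum_{j=1}^n\E_U\log^+|\det B^j(U)|
\]
has mean at most $(n+1)m$. Hence some basis $B$ has $|\det B|\ge\gamma$ and $\Psi(B)\le2(n+1)^2m$. For this basis, $\E\log^+\|U\|_{K_B}\le\Psi(B)+\log(1/\gamma)\lesssim1+m$ and $\log^+|K_B|\lesssim1+m$. Take $K=|K_B|^{-1/n}K_B$.
\end{proof}

\section{An incidence estimate for lines}\label{sec:lines}
Throughout this section $k=1$ and $n\ge2$. By Lemma~\ref{lem:form}, the following proposition is the case $k=1$ of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:lines}
For every $\eps>0$, every random flag $(\omega,x,t)$ in $\R^n$ satisfies
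\[
 D=h(\omega)+n\,h(t\mid L)-h(Z)\le\eps I+C_\eps .
\]
\end{proposition}

\begin{proof}
We may assume that $D\ge0$. Put $J=1+I$. For random variables $\xi,\xi'$ write
\[
 \xi\preceq\xi'\quad\text{if }\ \E(\xi-\xi')^+\lesssim J,\qquad
 \xi\simeq\xi'\quad\text{if }\ \E|\xi-\xi'|\lesssim J .
\]
These relations are transitive and can be added. We shall use two observations. If $\E e^{c(\xi-\xi')}\lesssim1$ for a fixed $c>0$, then $\xi\preceq\xi'$. If $\xi\preceq\xi'$ and $\E(\xi'-\xi)\lesssim J$, then $\xi\simeq\xi'$.

\step{Step 1: two points on a line.}
Let $t'$ be a copy of $t$ that is conditionally independent of $t$ given $L$, and let $Z'$ be the corresponding point. The pair $(Z,Z')$ is exchangeable. Put
\[
\begin{gathered}
 \alpha=-\log\varrho(\omega),\qquad\beta=-\log\varrho(x\mid\omega),\qquad\tau=-\log\varrho(t\mid L),\\
 \zeta=-\log\varrho(Z),\qquad\sigma=\log|t-t'|,
\end{gathered}
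\]
and define $\tau'$ and $\zeta'$ in the same way from $t'$ and $Z'$. Let
\[
 \phi=\log\frac{\varrho(Z\mid\omega)}{\varrho(Z)}=\zeta-\beta-\tau .
\]
Then $\E e^{-\phi}\le1$ and $\E\phi=I$, so $\phi\simeq0$. Therefore
\begin{equation}\label{eq:zeta}
 \zeta\simeq\beta+\tau,\qquad\zeta'\simeq\beta+\tau'.
\end{equation}

For $\theta\in\{\frac14,\frac34\}$ and any probability density $\varrho$ on $\R$, the Hardy--Littlewood--Sobolev inequality gives
\[
 \iint\varrho(t)^{1-\theta/2}\varrho(t')^{1-(1-\theta)/2}|t-t'|^{-1/2}\,dt\,dt'\lesssim1 .
\]
Applying this on each line, we obtain
\begin{equation}\label{eq:HLS}
 \E\exp\tfrac12\bigl(\theta\tau+(1-\theta)\tau'-\sigma\bigr)\lesssim1 .
\end{equation}
Since $\sigma$ is bounded above, it is integrable. By Jensen's inequality, $\E\sigma\ge h(t\mid L)-C$.

In polar coordinates, $dZ\,dZ'$ is a constant multiple of $|t-t'|^{n-1}dt\,dt'\,dx\,d\omega$. So, for a constant $c_n$,
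\[
 \chi:=\log\frac{\varrho(Z,Z')}{\varrho(Z)\varrho(Z')}
 =\zeta+\zeta'-\alpha-\beta-\tau-\tau'-(n-1)\sigma+c_n .
\]
Taking expectations and using \eqref{eq:identity},
\[
 0\le I(Z;Z')=\E\chi=I-D-(n-1)\bigl(\E\sigma-h(t\mid L)\bigr)+c_n .
\]
Because $D\ge0$ and $\E\sigma-h(t\mid L)\ge-C$, this yields both
\begin{equation}\label{eq:pair}
 I(Z;Z')\lesssim J\qquad\text{and}\qquad\E\sigma-h(t\mid L)\lesssim J .
\end{equation}
The first bound and $\E e^{-\chi}\le1$ give $\chi\simeq0$. The second bound and \eqref{eq:HLS} give $\sigma\simeq\theta\tau+(1-\theta)\tau'$ for both values of $\theta$. Subtracting, and then using \eqref{eq:zeta}, we find
\begin{equation}\label{eq:sigma}
 \tau\simeq\tau'\simeq\sigma,\qquad\zeta\simeq\zeta'.
\end{equation}
The chord $U=Z'-Z$ has conditional density $\varrho(U\mid Z)=e^{\chi-\zeta'}$. Hence
\begin{equation}\label{eq:chord}
 \zeta+\log\varrho(U\mid Z)\simeq0 .
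\end{equation}

\step{Step 2: a body at each point.}
Given $Z$, take $n$ conditionally independent copies of $(\omega,Z')$, and mark the quantities of the $l$th copy with the index $l$. Let $\Delta=|\det(\omega_1,\dots,\omega_n)|$. For fixed directions let $x_l(z)$ be the projection of $z$ to $\omega_l^\perp$. The Loomis--Whitney inequality, in the basis $\omega_1,\dots,\omega_n$, gives
\[
 \int_{\R^n}\Bigl(\Delta\prod_{l=1}^n\varrho\bigl(x_l(z)\mid\omega_l\bigr)\Bigr)^{\frac1{n-1}}dz\le1 .
\]
So the integrand, multiplied by $\prod_l\varrho(\omega_l)$, has total integral at most $1$ in $(z,\omega_1,\dots,\omega_n)$. The actual density of $(Z,\omega_1,\dots,\omega_n)$ is $e^{-\zeta}\prod_l\varrho(\omega_l)e^{\phi_l}$. By the second inequality in \eqref{eq:gibbs},
\[
 \frac1{n-1}\Bigl(\log\Delta-\sum_l\beta_l\Bigr)\preceq-\zeta+\sum_l\phi_l\simeq-\zeta .
\]
By \eqref{eq:zeta} and \eqref{eq:sigma} we have $\beta_l\simeq\zeta-\sigma_l$. Therefore
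\begin{equation}\label{eq:det}
 \log|\det(U_1,\dots,U_n)|=\log\Delta+\sum_l\sigma_l\preceq\zeta .
\end{equation}

Now apply Lemma~\ref{lem:body} to the law of $U$ given $Z=z$, with $v=1/\varrho(z)$. By \eqref{eq:chord} and \eqref{eq:det}, the hypotheses hold with a number $m(z)$ such that $\E m(Z)\lesssim J$. We obtain bodies $K(z)$ with
\begin{equation}\label{eq:bodies}
 \log|K(Z)|=\zeta,\qquad\E\log^+\|Z'-Z\|_{K(Z)}\lesssim J .
\end{equation}
They can be chosen measurably in $z$. Indeed, at the cost of a constant we may use only dilates of parallelepipeds with rational vertices, and take the first one in a fixed list that works.

\step{Step 3: the random walk.}
Define a Markov chain $Z_0,L_0,Z_1,L_1,\dots$ as follows. Start with $(Z_0,L_0,Z_1)=(Z,L,Z')$. Given $Z_l$, draw $L_l$ from the law of $L$ conditioned on $Z=Z_l$. Given $L_l$, draw $Z_{l+1}$ from the law of $Z$ conditioned on $L=L_l$. Each pair $(Z_l,Z_{l+1})$ has the law of $(Z,Z')$, so the chain $(Z_l)$ is stationary and reversible. Put
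\[
 I_l=I(Z_0;Z_l),\qquad K_l=K(Z_l).
\]
By data processing and \eqref{eq:pair}, $I_1\ge I_2\ge\dots\ge0$ and $I_1\lesssim J$. We claim that, for every $j\ge1$,
\begin{equation}\label{eq:walk}
 \E\log^+\|Z_0-Z_{2j}\|_{K_{2j}}\lesssim jJ .
\end{equation}

Let $N$ be the least nonnegative integer such that $Z_1$ lies in
\[
 S=(Z_0+e^NK_0)\cap(Z_2+e^NK_2).
\]
By \eqref{eq:bodies} and reversibility, $\E N\lesssim J$, and so $H(N)\lesssim J$ by \eqref{eq:label}. Since $Z_0$ and $Z_2$ are conditionally independent given $Z_1$, we have $I(Z_1;Z_0,Z_2)\le2I_1$. Also $S-S\subset2e^N(K_0\cap K_2)$. Hence
\[
 h(Z)-2I_1-H(N)\le h(Z_1\mid Z_0,Z_2,N)\le\E\log|K_0\cap K_2|+n\,\E N+n\log2 .
\]
Since $\E\log|K_2|=h(Z)$, the variable $R=n|K_2|/|K_0\cap K_2|\ge1$ satisfies $\E\log R\lesssim J$. By Lemma~\ref{lem:nested}, $K_2\subset RK_0$, and consequently $Z_2-Z_0\in2e^NRK_0$.

Let $N_l$ and $R_l$ be the same variables for the triple $(Z_{2l},Z_{2l+1},Z_{2l+2})$. Then $K_{2l}\subset R_0\cdots R_{l-1}K_0$, and the triangle inequality gives
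\[
 \log^+\|Z_{2j}-Z_0\|_{K_0}\le\log(2j)+\sum_{l<j}(N_l+\log R_l).
\]
The right side has expectation $\lesssim jJ$ by stationarity. Reversing time proves \eqref{eq:walk}.

\step{Step 4: conditioning on the end of the walk.}
Fix an integer $M\ge1$. We have $\sum_{j=1}^M(I_{2j-1}-I_{2j})\le I_1$, so there is $j\le M$ with
\[
 I_{2j-1}-I_{2j}\le I_1/M .
\]
Let $W=Z_{2j}$. The flag $(\omega,x,t)$ is conditionally independent of $W$ given $Z_1$, so
\begin{equation}\label{eq:infoW}
 I(\omega,x,t\,;W)\le I(Z_1;W)=I_{2j-1}<\infty .
\end{equation}
In particular, for almost every $w$ the flag conditioned on $W=w$ is a random flag. Let $D_w$ be its defect.

Since $t$ and $W$ are conditionally independent given $L$, we have $h(t\mid L,W)=h(t\mid L)$. By \eqref{eq:infoW}, $h(\omega\mid W)\ge h(\omega)-I_{2j-1}$. Finally, $h(Z\mid W)=h(Z)-I_{2j}$. Therefore
\begin{equation}\label{eq:lower}
 \E D_W\ge D-(I_{2j-1}-I_{2j})\ge D-CJ/M .
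\end{equation}

For an upper bound, apply Lemma~\ref{lem:local} to the conditioned flag, with center $w$ and body $K(w)$. We have $\E\log|K(W)|=h(Z)$, and by \eqref{eq:infoW}
\[
 h(Z\mid\omega,W)=h(Z)-I-I(Z;W\mid\omega)\ge h(Z)-I-I_1 .
\]
Together with \eqref{eq:walk}, this gives
\begin{equation}\label{eq:upper}
 \E D_W\le C\eta MJ+C_\eta .
\end{equation}
The constants $C$ in \eqref{eq:lower} and \eqref{eq:upper} depend only on $n$. With $\eta=M^{-2}$ we conclude that $D\le2C(1+I)/M+C_M$. It remains to take $M\ge2C/\eps$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{From lines to \texorpdfstring{$k$}{k}-planes}\label{subsec:planes}
We use the parametrization (M). By Proposition~\ref{prop:lines} in dimension $d+1$ and Lemma~\ref{lem:form}, the X-ray estimates hold in $\R^{d+1}$ in the parametrization (G), and hence in (M). Using Lemma~\ref{lem:form} again, every random flag $(v,y,s)\in[-1,1]^d\times\R^d\times\R$ satisfies
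\begin{equation}\label{eq:line}
 h(s,y+sv)\ge h(v)+(d+1)\,h(s\mid v,y)-\eps\,I(v\,;s,y+sv)-C_\eps .
\end{equation}

Let $(A,x,t)$ be a random flag for $k$-planes in $\R^n$, with $\Pi=(A,x)$ and $Z=(t,x+At)$. Write $A_1,\dots,A_k$ for the columns of $A$. Symbols such as $A_{<i}$ and $t_{>i}$ denote the corresponding tuples. Put
\[
 \lambda_i=h(t_i\mid\Pi,t_{>i}),\qquad\lambda=\sum_{i=1}^k\lambda_i=h(t\mid\Pi).
\]

\step{Step 1: the $i$th line problem.}
Fix $i$. We project along the first $i-1$ directions of the plane and freeze the last $k-i$ coordinates. Set
\[
 W_i=(A_{<i},t_{>i}),\qquad x_i=x+\sum_{j>i}t_jA_j,\qquad Z_i=(t_i,\,x_i+t_iA_i)\in\R^{d+1}.
\]
The substitution $x\mapsto x_i$ preserves volume, so $(W_i,A_i,x_i,t_i)$ is bounded and has finite entropy. Conditioned on $W_i$, the triple $(A_i,x_i,t_i)$ is therefore almost surely a random flag in $\R^{d+1}$, and its point is $Z_i$. Apply \eqref{eq:line} and average over $W_i$. Since $(A_i,x_i,W_i)$ is a function of $(\Pi,t_{>i})$, we have $h(t_i\mid A_i,x_i,W_i)\ge\lambda_i$. Hence
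\begin{equation}\label{eq:ith}
 h(Z_i\mid W_i)\ge h(A_i\mid W_i)+(d+1)\lambda_i-\eps\,I(A_i;Z_i\mid W_i)-C_\eps .
\end{equation}

\step{Step 2: restoring the other coordinates.}
For fixed $A_{<i}$, the map $Z\mapsto(t_{>i},Z_i,t_{<i})$ is a volume-preserving bijection. So
\[
 h(Z)\ge h(Z\mid A_{<i})=h(t_{>i}\mid A_{<i})+h(Z_i\mid W_i)+h(t_{<i}\mid Z_i,W_i).
\]
The pair $(Z_i,W_i)$ is a function of $(\Pi,t_{\ge i})$, so the last term is at least $\sum_{j<i}\lambda_j$. Expanding $h(A_i,t_{>i}\mid A_{<i})$ in two ways gives
\[
 h(t_{>i}\mid A_{<i})+h(A_i\mid W_i)=h(A_i\mid A_{<i})+h(t_{>i}\mid A_{\le i})\ge h(A_i\mid A_{<i})+\sum_{j>i}\lambda_j .
\]
The error term satisfies
\[
 I(A_i;Z_i\mid W_i)\le I(A_i;t_{>i},Z_i\mid A_{<i})\le I(A_i;Z\mid A_{<i}).
\]
Combining these bounds with \eqref{eq:ith}, we obtain
\begin{equation}\label{eq:onei}
 h(Z)\ge h(A_i\mid A_{<i})+\lambda+d\lambda_i-\eps\,I(A_i;Z\mid A_{<i})-C_\eps .
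\end{equation}

\step{Step 3: summation.}
Add \eqref{eq:onei} over $1\le i\le k$. By the chain rules and $k+d=n$,
\[
 k\,h(Z)\ge h(A)+n\,h(t\mid\Pi)-\eps\,I(A;Z)-kC_\eps .
\]
This is $D\le\eps I+kC_\eps$, and Theorem~\ref{thm:main} follows from Lemma~\ref{lem:form}. \qed

\subsection{From mixed norms to maximal functions}
We prove Theorem~\ref{thm:maximal}.

\step{Part (i).}
First let $f$ be supported in a ball of radius $O(1)$. Choose $p<n/k$ so close to $n/k$ that the exponent $r$ in \eqref{eq:range} satisfies $d/r<\eps$ and that $dp'\ge n$. By H\"older's inequality in $\pi^\perp$,
\[
 M_\delta f(\pi)\lesssim\delta^{-d/r}\,\bigl\|T_k|f|(\pi,\cdot)\bigr\|_r .
\]
Theorem~\ref{thm:main} gives $\|M_\delta f\|_n\lesssim_\eps\delta^{-\eps}\|f\|_p\lesssim\delta^{-\eps}\|f\|_{n/k}$. For general $f$, each plate meets $O(1)$ unit lattice cubes $Q$. Since $n\ge n/k$,
\[
 \|M_\delta f\|_n^n\lesssim\sum_Q\|M_\delta(f\mathbf 1_Q)\|_n^n
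 \lesssim_\eps\delta^{-n\eps}\sum_Q\|f\mathbf 1_Q\|_{n/k}^n\le\delta^{-n\eps}\|f\|_{n/k}^n .
\]

\step{Part (ii).}
We follow Bourgain \cite{Bo}. With $g_j$ as in \eqref{eq:smoothing}, put $f_j=g_j*(\psi_j+\psi_{j-1})$. The partial sums of $\sum_jf_j$ are $f*\psi_j*\psi_j$, so they converge uniformly to $f$. We claim that, for all $f$ supported in the unit ball,
\begin{equation}\label{eq:threebounds}
\begin{gathered}
 \|T_kf_j\|_{n,\infty}\lesssim_\eps2^{j\eps}\|f\|_{n/k},\qquad
 \|T_kf_j\|_{\infty,\infty}\lesssim\|f\|_\infty,\\
 \|T_kf_j\|_{1,\infty}\lesssim2^{-j/(2n)}\|f\|_n .
\end{gathered}
\end{equation}
The first bound follows from part (i), because $|T_kf_j|\lesssim M_{2^{-j}}f$. The second is trivial.

For the third, let $r=2nd$. On $\pi^\perp$, the function $T_kf_j$ is the convolution of $T_kg_j$ with $T_k(\psi_j+\psi_{j-1})$. Hence
\[
 \|T_kf_j(\pi,\cdot)\|_\infty\lesssim2^{jd/r}\|T_kg_j(\pi,\cdot)\|_r .
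\]
A uniformly random $\pi$ can be generated by choosing a direction $\omega$ and then a $(k-1)$-dimensional subspace $\pi'\subset\omega^\perp$. Then $T_kg_j(\pi,\cdot)$ is the $(k-1)$-plane transform of $T_1g_j(\omega,\cdot)$ at $\pi'$. Apply Theorem~\ref{thm:main} in $\omega^\perp$, with $q=1$ and with the exponent $p_0<\frac{n-1}{k-1}\le n$ that corresponds to $r$. Since $g_j$ has bounded support, \eqref{eq:smoothing} gives
\[
 \|T_kg_j\|_{1,r}\lesssim\|T_1g_j\|_{1,p_0}\lesssim\|T_1g_j\|_{n,n}\lesssim2^{-j/n}\|f\|_n .
\]
As $d/r=1/(2n)$, the claim follows.

Linearize the supremum in $x$, and interpolate the three bounds in \eqref{eq:threebounds} with weights $1-n\gamma$, $(n-1)\gamma$ and $\gamma$, where $\gamma>0$ is small. This gives
\[
 \|T_kf_j\|_{n,\infty}\lesssim_\eps2^{j(\eps-\gamma/(2n))}\|f\|_{p_\gamma},\qquad
 \frac1{p_\gamma}=(1-n\gamma)\frac kn+\frac\gamma n .
\]
Choose $\gamma$ so that $p_\gamma\le p$, then $\eps<\gamma/(2n)$, and sum over $j$. \qed

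\subsection{Finite fields}
We prove Theorem~\ref{thm:finite}. Every $k$-dimensional subspace of $\F^n$ is a graph over one of the $\binom nk$ coordinate subspaces. So it suffices to use the parametrization (M), with $A\in\F^{d\times k}$, counting measures and Shannon entropy.

In this setting Lemma~\ref{lem:duality} also holds for $r=\infty$, with the term $\frac1rh(x\mid a)$ omitted. In its proof, take $\Phi(a)=\max_xF(a,x)$ and replace the second logarithm by $\log(F(a,x)/\Phi(a))\le0$. To get equality, let $x$ be a function of $a$ that attains the maximum. Theorem~\ref{thm:EOT} in $\F^{d+1}$ therefore says that every random triple $(v,y,s)\in\F^d\times\F^d\times\F$ satisfies
\[
 H(s,y+sv)\ge H(v)+(d+1)H(s\mid v,y)-d\log|\F|-C .
\]
Repeat Section~\ref{subsec:planes} with this inequality in place of \eqref{eq:line}. That argument uses only the chain rule, the fact that conditioning lowers entropy, and invariance under measure-preserving bijections. It yields
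\[
 H(t\mid\Pi)+\frac1nH(A)\le\frac knH(Z)+\frac{kd}n\log|\F|+C .
\]
By duality, $\|T_kf\|_{n,\infty}\le e^C|\F|^{kd/n}\|f\|_{n/k}$ for $f\ge0$. This is Theorem~\ref{thm:finite}. \qed

\begin{thebibliography}{99}

\bibitem{Bo}
J. Bourgain,
\emph{Besicovitch type maximal operators and applications to Fourier analysis},
Geom. Funct. Anal. \textbf{1} (1991), 147--187.

\bibitem{CC}
E. A. Carlen and D. Cordero-Erausquin,
\emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities},
Geom. Funct. Anal. \textbf{19} (2009), 373--405.

\bibitem{Ch}
M. Christ,
\emph{Estimates for the $k$-plane transform},
Indiana Univ. Math. J. \textbf{33} (1984), 891--910.

\bibitem{ChQ}
M. Christ,
\emph{Quasiextremals for a Radon-like transform},
preprint, arXiv:1106.0722 (2011).

\bibitem{CT}
T. M. Cover and J. A. Thomas,
\emph{Elements of information theory}, second edition, Wiley, 2006.

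\bibitem{DDL}
M. Dhar, Z. Dvir, and B. Lund,
\emph{Simple proofs for Furstenberg sets over finite fields},
Discrete Anal. (2021), Paper No.~22.

\bibitem{Dr}
S. W. Drury,
\emph{$L^p$ estimates for the X-ray transform},
Illinois J. Math. \textbf{27} (1983), 125--129.

\bibitem{DNO}
J. Duoandikoetxea, V. Naibo, and O. Oruetxebarria,
\emph{$k$-plane transforms and related operators on radial functions},
Michigan Math. J. \textbf{49} (2001), 265--276.

\bibitem{EOT}
J. S. Ellenberg, R. Oberlin, and T. Tao,
\emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields},
Mathematika \textbf{56} (2010), 1--25.

\bibitem{LT}
I. {\L}aba and T. Tao,
\emph{An x-ray transform estimate in $\R^n$},
Rev. Mat. Iberoamericana \textbf{17} (2001), 375--407.

\bibitem{LPSW}
C.-K. Lai, Y. Pang, R. Sethi, and C. Wang,
\emph{The Kakeya problem for codimension-two planes in $\R^n$},
preprint, arXiv:2610.10603 (2026).

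\bibitem{OS}
D. M. Oberlin and E. M. Stein,
\emph{Mapping properties of the Radon transform},
Indiana Univ. Math. J. \textbf{31} (1982), 641--650.

\bibitem{Ob07}
R. Oberlin,
\emph{Bounds for Kakeya-type maximal operators associated with $k$-planes},
Math. Res. Lett. \textbf{14} (2007), 87--97.

\bibitem{Ob10}
R. Oberlin,
\emph{Two bounds for the X-ray transform},
Math. Z. \textbf{266} (2010), 623--644.

\bibitem{OAI}
OpenAI,
\emph{Local smoothing for the Euclidean wave equation},
preprint, October 25, 2026, \url{https://github.com/openai/math}.

\bibitem{Tao99}
T. Tao,
\emph{The Bochner--Riesz conjecture implies the restriction conjecture},
Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{TaoReg}
T. Tao,
\emph{Szemer\'edi's regularity lemma revisited},
Contrib. Discrete Math. \textbf{1} (2006), 8--28.

\bibitem{TaoSum}
T. Tao,
\emph{Sumset and inverse sumset theory for Shannon entropy},
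Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\bibitem{Wang1}
X. Wang,
\emph{Restriction estimates using multilinear Kakeya},
preprint, arXiv:2610.17752 (2026).

\bibitem{Wang2}
X. Wang,
\emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective},
preprint, arXiv:2611.30274 (2026).

\bibitem{Wo98}
T. Wolff,
\emph{A mixed norm estimate for the X-ray transform},
Rev. Mat. Iberoamericana \textbf{14} (1998), 561--600.

\bibitem{Wo99}
T. Wolff,
\emph{Recent work connected with the Kakeya problem},
in Prospects in Mathematics, Amer. Math. Soc., 1999, 129--162.

\end{thebibliography}
\end{document}
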